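\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\md}{\operatorname{md}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\CAT}{\mathrm{CAT}}

\begin{document}

\title{Isoperimetric constants and the connectivity of metric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lytchak and Wenger asked whether a quadratic isoperimetric inequality with constant between $\frac1{4\pi}$ and $\frac1{2\pi}=0.159\ldots$ has topological consequences. We show that it does. A complete length space with constant at most $0.15$ is $2$-connected, and one with constant close enough to $\frac1{4\pi}$ is contractible. On the other hand, every sphere of dimension at least three carries Riemannian metrics with constant below $\frac1{2\pi}$. As an application we obtain higher finiteness properties of groups from the constant in a quadratic Dehn function.
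\end{abstract}

\maketitle

\section{Statement of the main results}

The isoperimetric constant $C(X)$ of a complete length space $X$ is the least $C$ such that every Lipschitz loop of length $L$ in $X$ has filling area at most $CL^2$. Here loops are filled by discs and area means parametrized Hausdorff area, see Section~\ref{sec:prelim}. Small values of this number are well understood. Wenger's analytic approach to metric trees \cite{W-trees} led him to the sharp constant $\frac1{4\pi}$ for Gromov hyperbolicity \cite{W-sharp}. It is now known that $C(X)<\frac1{4\pi}$ characterizes metric trees and that $C(X)\le\frac1{4\pi}$ characterizes $\CAT(0)$ spaces \cite{LWY, LW-CAT, SW}. All these spaces are contractible, whereas the round $2$-sphere has constant $\frac1{2\pi}$. In the introduction of \cite{LW-CAT}, Lytchak and Wenger ask whether anything can be said about the topology of $X$ in the range
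\[
0.0795\ldots=\frac1{4\pi}<C(X)<\frac1{2\pi}=0.1591\ldots
\]
Finiteness of $C(X)$ is known to control the fundamental group \cite{Pap-cones, LWY}, so the question concerns the higher homotopy groups. Our main result shows that $\pi_2$ vanishes on most of this interval.

\begin{thm}\label{thm:main}
Every complete length space $X$ with $C(X)\le 0.15$ is $2$-connected. If $X$ has property {\rm(ET)}, for example if it is a Riemannian manifold, then $C(X)\le0.155$ suffices.

In both cases, for $k\le2$ every continuous map $\varphi:S^k\to X$ has a continuous extension $B^{k+1}\to X$ whose image has diameter at most $K\diam\varphi(S^k)$, where $K$ is a universal constant.
\end{thm}

Property (ET) says that tangent planes are Euclidean, see Section~\ref{sec:prelim}. No local compactness or local contractibility is assumed. Near the lower end of the interval all topology disappears, with a pinching constant that does not depend on any dimension.

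\begin{thm}\label{thm:AR}
There is a universal $\varepsilon_0>0$ such that every complete length space $X$ with $C(X)\le\frac1{4\pi}+\varepsilon_0$ is an absolute retract. In particular, $X$ is contractible.
\end{thm}

One might expect contractibility to persist up to the constant of the round sphere. This is false, and already $\pi_3$ can be non-trivial below that value.

\begin{thm}\label{thm:spheres}
For every $n\ge3$ there are smooth Riemannian metrics $g$ on $S^n$, arbitrarily $C^\infty$-close to the round metric, with $C(S^n,g)<\frac1{2\pi}$.
\end{thm}

By Poincar\'e duality, Theorem~\ref{thm:main} gives a lower bound which holds for all metrics on a given manifold.

\begin{cor}
If a closed Riemannian manifold $M$ of dimension $4$ or $5$ is not a homotopy sphere, then $C(M)>0.155$.
\end{cor}

There is also a large scale version. We write $\delta_X$ for the Dehn function of $X$.

\begin{cor}\label{cor:groups}
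Let $G$ be a finitely generated group which is quasi-isometric to a complete length space $X$, and set $C:=\limsup_{r\to\infty}\delta_X(r)/r^2$.
\begin{enumerate}
\item If $C\le0.15$, then all asymptotic cones of $G$ are $2$-connected, $G$ is of type $F_3$, and its second order Dehn function is polynomially bounded.
\item If $C\le\frac1{4\pi}+\varepsilon_0$, then all asymptotic cones of $G$ are contractible and $G$ is of type $F_\infty$.
\end{enumerate}
\end{cor}

Some bound on $C$ is necessary, because Stallings' group has quadratic Dehn function \cite{DERY} and is not of type $F_3$. The corollary shows that every quasi-isometric model of this group has $C>0.15$. For $C\le\frac1{4\pi}$ the asymptotic cones of $X$ are $\CAT(0)$ by \cite{W-almost, SW, IW}, and finiteness properties of groups with such models were obtained by Kar \cite{Kar} and Zaremsky \cite{Zar}. We know of no earlier result of this kind for a constant above $\frac1{4\pi}$.

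The optimal constants are not determined here. The round $2$-sphere shows that the numbers $0.15$ and $0.155$ in Theorem~\ref{thm:main} are within $6\%$ and $3\%$ of the best possible ones. We do not know whether the theorem holds for all $C(X)<\frac1{2\pi}$. The number $\varepsilon_0$ comes from a compactness argument and is not explicit.

\subsection{Outline of the proof of Theorem~\ref{thm:main}}
The main step is an inequality on the $2$-sphere. For a Riemannian metric of total area $\alpha$ it provides a Jordan curve, of some length $L$, both sides of which have area at least $0.155L^2+\eta\alpha$. Here $\eta>0$ is universal. The curve is a great circle in a conformal parametrization which is balanced in the sense of Hersch \cite{Hersch}. Great circles need not bisect the area. However, we show by spherical harmonics that their imbalance is almost entirely compensated by a gain in their average length (Lemma~\ref{lem:circles}).

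Given a Lipschitz sphere in $X$, we cut it along such a curve and cap off both halves with an isoperimetric filling. Each of the two new spheres is smaller than the original by a definite factor. After a bounded number of steps only spheres of small area remain, and these can be contracted close to $X$ in an ambient Banach space (Proposition~\ref{prop:contract}). Doing this at all scales yields a contraction inside $X$. To treat non-Euclidean tangent planes we use an area which is adapted to averaging over great circles and exceeds the Hausdorff area by less than $3.3\%$.

Averaging over great circles goes back to Pu \cite{Pu}, and Spielman and Teng \cite{ST} combined it with a conformal normalization to find planar separators. Papasoglu \cite{Pap-Cheeger} used short balanced cuts of surfaces to study filling inequalities in dimension two. For our purpose the constant in the cut is decisive, since the cap must be smaller than the piece which it replaces.

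\section{Preliminaries}\label{sec:prelim}

\subsection{Metric derivatives, area and isoperimetric constants}
We write $B^{k+1}$ and $S^k$ for the closed unit ball and the unit sphere of $\R^{k+1}$, and $\ell(\gamma)$ for the length of a curve. A Lipschitz map $u$ from a surface to a metric space has at almost every point $z$ a metric derivative
\[
\md u_z(v)=\lim_{t\searrow0}\frac{d(u(z+tv),u(z))}{t},
\]
and this is a seminorm \cite{Kirchheim, KS}. A Sobolev map $u\in W^{1,2}(B^2,X)$ has an approximate metric derivative almost everywhere, see \cite{LW-Plateau}, which we denote by the same symbol. For a norm $s$ on $\R^2$ set $J(s):=\pi/|\{s\le1\}|$, where $|\cdot|$ is Lebesgue measure. For a degenerate seminorm set $J(s):=0$. The Hausdorff area of $u$ is $\Area(u):=\int J(\md u_z)\,dz$. If $u$ is Lipschitz, then its image has $\mathcal H^2$-measure at most $\Area(u)$.

For a Lipschitz loop $\gamma:S^1\to X$, let $\Fill(\gamma)$ be the infimum of $\Area(u)$ over all $u\in W^{1,2}(B^2,X)$ with trace $\gamma$. We set
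\[
\delta_X(r):=\sup\{\Fill(\gamma):\ell(\gamma)\le r\},\qquad C(X):=\sup_{r>0}\frac{\delta_X(r)}{r^2}.
\]
Lipschitz discs are Sobolev, and the proof of Theorem~\ref{thm:spheres} uses only Lipschitz discs. Hence all our results also hold if $C(X)$ is defined with Lipschitz discs, as in \cite{LW-CAT}. Following \cite{LW-Plateau}, $X$ has property (ET) if, for every $u\in W^{1,2}(B^2,X)$, almost every $\md u_z$ is Euclidean or degenerate.

\subsection{Ultralimits}
We use two recent theorems. Stadler and Wenger \cite[Theorem A]{SW} proved that a complete length space with $C(X)\le\frac1{4\pi}$ is $\CAT(0)$, see also \cite[Theorem 1.4]{IW}. Ikonen and Wenger \cite[Theorem 1.7]{IW} proved that filling area is lower semicontinuous in the following sense. If $X_\omega$ is an ultralimit of pointed complete length spaces $X_n$, and $\gamma$ is the ultralimit of a bounded sequence of uniformly Lipschitz loops $\gamma_n$ in $X_n$, then $\Fill(\gamma)\le\lim_\omega\Fill(\gamma_n)$.

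Every Lipschitz loop $\gamma$ in $X_\omega$ is such a limit, with $\lim_\omega\ell(\gamma_n)\le\ell(\gamma)$. To see this, choose representatives for the values of $\gamma$ at the dyadic points. In $X_n$ join those of level $k(n)$ by almost shortest curves, where $k(n)\to\infty$ slowly enough along $\omega$. Therefore:

\begin{prop}\label{prop:ultra}
If $\lim_\omega\delta_{X_n}(r)\le Cr^2$ for every $r>0$, then $C(X_\omega)\le C$.
\end{prop}

\subsection{Neighborhoods and spheres of small area}
We regard $X$ as a closed subset of the Banach space $E:=\ell^\infty(X)$ and write
\[
N_r:=\{y\in E:\dist(y,X)<r\}.
\]
Lipschitz maps into $E$ extend from subsets without increase of the Lipschitz constant.

\begin{lem}\label{lem:small}
There is a universal $c_1$ such that every Lipschitz map $u:S^2\to E$ with $\Area(u)<a^2$ is null-homotopic within distance $c_1a$ of its image.
\end{lem}

\begin{proof}
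The Urysohn $1$-width of a compact metric space is at most a universal multiple of the square root of its $2$-dimensional Hausdorff content \cite{LLNR}. Thus $Y:=u(S^2)$ has a finite open cover of multiplicity at most two by sets of diameter at most $c_1a$. Let $p$ be the map from $Y$ to the nerve given by a partition of unity. Let $q$ be the piecewise affine map from the nerve to $E$ which sends each vertex to a point of the corresponding set. The image of $q$ and the linear homotopy from $u$ to $q\circ p\circ u$ stay within $c_1a$ of $Y$. Since the nerve is a graph, $p\circ u$ is null-homotopic.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

For a seminorm $s$ on $\R^2$ define
\[
J^*(s):=\inf_{T\in \mathrm{SL}_2(\R)}\Big(\frac1{2\pi}\int_{S^1}s(Tv)\,dv\Big)^2,
\qquad\text{and set}\qquad \A(u):=\int J^*(\md u_z)\,dz .
\]
This way of deriving an area from an energy is taken from \cite{LW-energy}. The functional $\A$ is invariant under bilipschitz changes of parameter. Diagonal matrices $T$ show that
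\begin{equation}\label{eq:product}
J^*(s)\le 2\,s(e_1)\,s(e_2).
\end{equation}
In particular, if a loop of length $L$ in $E$ is coned off linearly from one of its points, the resulting disc satisfies $\A\le L^2$.

\begin{lem}\label{lem:areas}
We have $J\le J^*\le\frac{32}{\pi^3}J$. Moreover, $J^*(s)=J(s)$ if $s$ is Euclidean or degenerate.
\end{lem}

\begin{proof}
The second statement is immediate. For a norm $s$, the number $1/J(s)$ is the mean of $s^{-2}$ over $S^1$. As $J$ is $\mathrm{SL}_2(\R)$-invariant, Jensen's inequality gives $J\le J^*$.

For the upper bound we may assume by approximation that $s$ is polygonal. Then $s(v)=\sum_i t_i|\langle v,v_i\rangle|$ with unit vectors $v_i$ and $t_i>0$, and the mean of $s\circ T$ is $\frac2\pi\sum t_i|T^{\top}v_i|$. This function of $T$ attains its minimum. We may assume that it does so at the identity and that $\sum t_i=2$, so that $J^*(s)=16/\pi^2$. The first order condition reads $\sum t_i\,v_i\otimes v_i=\mathrm{Id}$. Under this condition the Brascamp--Lieb inequality in the form of Ball \cite{Ball} states that
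\[
\int_{\R^2}\prod_i f_i(\langle v,v_i\rangle)^{t_i}\,dv\le\prod_i\Big(\int_\R f_i\Big)^{t_i}
\]
for integrable $f_i\ge0$. As in \cite{Ball}, take $f_i(t)=e^{-|t|}$ to get $2|\{s\le1\}|=\int e^{-s}\le4$. Hence $J(s)\ge\pi/2$.
\end{proof}

From now on $c_0:=0.155$. We say that a complete length space $X$ has property $(*)$ if, for every $\delta>0$, every Lipschitz loop $\gamma$ in $X$ extends to a Lipschitz map $u:B^2\to N_\delta$ with
\[
\A(u)\le c_0\,\ell(\gamma)^2+\delta .
\]
This property is preserved by rescaling the metric.

\begin{lem}\label{lem:star}
The spaces in Theorem~\ref{thm:main} have property $(*)$.
\end{lem}

\begin{proof}
We have $0.15\cdot32/\pi^3<0.1549$. So in both cases Lemma~\ref{lem:areas} gives a Sobolev disc $v$ in $X$ with trace $\gamma$ and $\A(v)\le c_0\ell(\gamma)^2+\delta/2$. Extend $v$ to the disc of radius $2$ by $v(z):=\gamma(z/|z|)$. The extension is a Sobolev map with the same area.

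Outside a null set we have $d(v(z),v(z'))\le|z-z'|(g(z)+g(z'))$, where $g\in L^2$ is a multiple of the maximal function of the minimal upper gradient, see \cite{HKST}. Note that $g$ is bounded on $\{|z|\ge\frac32\}$. Let $m_\lambda$ be the measure of $\{g>\lambda\}$, so that $\lambda^2m_\lambda\to0$ as $\lambda\to\infty$. Restrict $v$ to $\{g\le\lambda\}$, minus the null set, and extend it to a $2\lambda$-Lipschitz map $u$ into $E$. For large $\lambda$ this map has the same boundary values as $v$. Its image lies within $O(\lambda\sqrt{m_\lambda})$ of $X$, and $\A(u)\le\A(v)+4\lambda^2m_\lambda$.
\end{proof}

We now come to the inequality on the sphere. Let $\sigma$ be the rotation invariant probability measure on $S^2$. All norms in the next lemma refer to $\sigma$.

\begin{lem}\label{lem:circles}
Let $\rho\ge0$ be a function on $S^2$ with $\int\rho^2\,d\sigma=1$ and $\int\xi\,\rho(\xi)^2\,d\sigma(\xi)=0$. For $w\in S^2$ set $\beta(w):=\int\sign\langle w,\xi\rangle\,\rho(\xi)^2\,d\sigma(\xi)$. Then
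\[
\int\sqrt{1-|\beta|}\,d\sigma\ \ge\ 0.987\int\rho\,d\sigma+0.0004 .
\]
\end{lem}

\begin{proof}
Write $\rho=m+\rho_-+\rho_+$, where $m=\int\rho\,d\sigma$, the function $\rho_-$ is odd, and $\rho_+$ is even with mean zero. With $a:=\|\rho_-\|_2$ and $b:=\|\rho_+\|_2$ we have $m^2+a^2+b^2=1$.

Let $H$ be the integral operator with kernel $k(\langle w,\xi\rangle)$, where $k(t):=\sign t-\frac32t$. It annihilates even functions and linear functions. By the Funk--Hecke formula it multiplies spherical harmonics of odd degree $n\ge3$ by
\[
\int_0^1P_n(t)\,dt=\frac{P_{n-1}(0)}{n+1},
\]
where $P_n$ is the Legendre polynomial. These numbers have modulus at most $\frac18$. Moreover $\int_0^1|k|=\frac5{12}$ and $\int_0^1k^2=\frac14$. Hence
\[
\|Hf\|_2\le\tfrac18\|f\|_2,\qquad\|Hf\|_1\le\tfrac5{12}\|f\|_1,\qquad\|Hf\|_2\le\tfrac12\|f\|_1 .
\]
The assumption on the center of mass gives $\beta=H(\rho^2)=2mH\rho_-+2H(\rho_-\rho_+)$. Therefore
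\[
\|\beta\|_1\le\frac{ma}4+\frac56ab,\qquad\|\beta\|_2\le\frac{ma}4+ab .
\]

Put $\kappa:=0.987$. We have $ma\le\frac12$ and $ab\le\frac12(1-m^2)\le\min\{\frac12,1-m\}$. It follows that
\[
\|\beta\|_2^2\le\frac{a^2}{16}+\frac{ab}4+\kappa(1-m)^2+\frac{1-\kappa}2\,ab .
\]
Now use the inequality $2\sqrt{1-t}\ge2-t-t^2$ on $[0,1]$ and the identity $2-2m=a^2+b^2+(1-m)^2$. Since $\frac56+\frac14+\frac{1-\kappa}2<1.09$ and $1.09^2/(4\kappa)<0.301$, we obtain
\begin{align*}
2\int\sqrt{1-|\beta|}\,d\sigma-2\kappa m
&\ge2(1-\kappa)-\frac a4+\Big(\kappa-\frac1{16}\Big)a^2-1.09\,ab+\kappa b^2\\
&\ge0.026-\frac a4+0.6235\,a^2\\
&\ge0.026-\frac1{64\cdot0.6235}>0.0008 .\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{prop:cut}
Let $\eta:=8\cdot10^{-8}$, and let $u$ be a Lipschitz map from $S^2$ to a metric space with $\A(u)<\alpha$. Then there is a smooth Jordan curve $\Gamma\subset S^2$ whose complementary discs $D_+$ and $D_-$ both satisfy
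\[
\A(u|_{D_\pm})+c_0\,\ell(u|_\Gamma)^2\le(1-\eta)\,\alpha .
\]
\end{prop}

\begin{proof}
We may assume that $u$ is not constant. For a Riemannian metric $g$ on $S^2$, let $\rho_g(z)$ be the mean of $\md u_z$ over the unit circle of $g_z$. The measure $\mu_g:=\rho_g^2\,dA_g$ depends only on the conformal class of $g$. By the definition of $J^*$, the pointwise infimum of its density over all $g$ is the density of $\A(u)$.

By monotone convergence there are a number $\Lambda$ and a measurable metric $g$, lying between $\Lambda^{-1}$ and $\Lambda$ times the round metric, with $\alpha':=\mu_g(S^2)<\alpha$. Approximate $g$ almost everywhere by smooth metrics with the same bounds. By dominated convergence we may then assume that $g$ is smooth. By uniformization we may precompose $u$ with a diffeomorphism and assume that $g$ is round. Every non-zero finite measure on $S^2$ without atoms can be moved by a conformal diffeomorphism so that its center of mass is the origin \cite{Hersch}. So we may also assume that $\mu_g$ has this property.

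Lemma~\ref{lem:circles} now applies to $\rho:=\sqrt{4\pi/\alpha'}\,\rho_g$. Let $L(w)$ be the length of $u$ along the great circle with pole $w$. Integration over the unit tangent bundle gives
\[
\int L\,d\sigma=2\pi\int\rho_g\,d\sigma=\sqrt{\pi\alpha'}\int\rho\,d\sigma .
\]
Hence there is a $w$ with
\[
\sqrt{1-|\beta(w)|}\ge0.987\,\frac{L(w)}{\sqrt{\pi\alpha'}}+0.0004 .
\]
Let $\Gamma$ be the great circle with this pole. Since $0.987^2/(2\pi)>0.155$, we get
\[
\min\{\mu_g(D_+),\mu_g(D_-)\}=\frac{1-|\beta(w)|}2\,\alpha'\ge c_0L(w)^2+\eta\alpha' .
\]
Therefore $\A(u|_{D_\pm})\le\mu_g(D_\pm)\le(1-\eta)\alpha'-c_0L(w)^2$.
\end{proof}

To iterate the proposition we have to fill loops which only lie near $X$, and we have to bound the diameter of the fillings.

\begin{lem}\label{lem:fill}
For all $\delta,L_0>0$ there exist $\delta',R>0$ with the following property. If $X$ has property $(*)$, then every Lipschitz loop $\gamma$ in $N_{\delta'}$ of length $L\le L_0$ extends to a Lipschitz map $u:B^2\to N_\delta$ with
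\[
\A(u)\le c_0L^2+\delta\qquad\text{and}\qquad\diam u(B^2)\le R .
\]
\end{lem}

\begin{proof}
Let $\tau>0$ be small in terms of $\delta$ and $L_0$. Choose an integer $n\ge L_0/\tau$ and set $\delta':=\tau/(3n)$. Divide $\gamma$ into $n$ arcs of length at most $\tau$. Move their endpoints into $X$ by less than $\delta'$, and join consecutive ones by almost shortest curves in $X$. This gives a Lipschitz loop $\gamma'$ in $X$ with $\ell(\gamma')\le L+\tau$ and $\|\gamma-\gamma'\|\le4\tau$ everywhere. By \eqref{eq:product} the linear homotopy between the two loops has $\A\le8\tau(L+\tau)$. Fill $\gamma'$ using $(*)$. For small $\tau$ we obtain a Lipschitz extension $v:B^2\to N_{5\tau}$ of $\gamma$ with
\[
\A(v)\le c_0L^2+\delta/2<\alpha:=c_0L_0^2+\delta .
\]

Next we cut off the distant parts of $v$. Let $h(z):=\|v(z)-\gamma(1)\|$. At almost every point the seminorm $s:=\md v_z$ satisfies $|\langle\nabla h,\cdot\rangle|\le s$. We claim that
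\[
s(\nabla h^\perp)\le\tfrac4\pi J(s).
\]
We may suppose that $\nabla h\ne0$. If $s$ is degenerate, then its kernel is spanned by $\nabla h^\perp$. Otherwise its unit ball lies in a strip of width $2/|\nabla h|$, and its chords parallel to the strip have length at most $2|\nabla h|/s(\nabla h^\perp)$. This proves the claim.

By mollification and dominated convergence there is thus a smooth function $\tilde h$ with $|\tilde h-h|<1$ and $\int\md v_z(\nabla\tilde h^\perp)\,dz\le2\alpha$. By the coarea formula and Sard's theorem, $\tilde h$ has a regular value
\[
t\in(L_0+1,\;L_0+1+3\alpha/\tau)
\]
such that $v$ has total length at most $\tau$ along $\{\tilde h=t\}$. This level set consists of finitely many smooth Jordan curves in the interior of $B^2$. On the discs bounded by the outermost ones, replace $v$ by linear cones, and call the result $u$. The complement of these discs is connected, contains $S^1$ and misses the level set, so $\tilde h<t$ there. Thus $u$ takes values in $N_{6\tau}$, stays within $t+1+\tau$ of $\gamma(1)$, and satisfies $\A(u)\le\A(v)+\tau^2$. This proves the lemma if $\tau$ is small enough.
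\end{proof}

\begin{prop}\label{prop:contract}
For all $\alpha,\varepsilon>0$ there exist $\delta,R>0$ with the following property. If $X$ has property $(*)$, then every Lipschitz map $u:S^2\to N_\delta$ with $\A(u)<\alpha$ is null-homotopic in the set of points of $N_\varepsilon$ at distance at most $R$ from $u(S^2)$.
\end{prop}

\begin{proof}
Fix $\varepsilon$. For $\alpha\le(\varepsilon/2c_1)^2$ the statement follows from Lemma~\ref{lem:small}, with $\delta=R=\varepsilon/2$. It is therefore enough to prove it for $\alpha$, assuming that it holds for $(1-\eta/2)\alpha$ with constants $\delta_1$ and $R_1$.

Apply Lemma~\ref{lem:fill} to the numbers $\min\{\delta_1,\eta\alpha/4\}$ and $L_0=\sqrt{\alpha/c_0}$. Call the resulting constants $\delta'$ and $R'$, and set $\delta:=\min\{\delta_1,\delta'\}$. Given $u$, let $\Gamma$ and $D_\pm$ be as in Proposition~\ref{prop:cut}. The loop $u|_\Gamma$ has length at most $L_0$, so it bounds a disc $v$ as in Lemma~\ref{lem:fill}. Gluing $v$ to $u|_{D_\pm}$ yields two Lipschitz spheres $u_\pm$ in $N_{\delta_1}$ with
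\[
\A(u_\pm)\le(1-\eta)\alpha+\frac{\eta\alpha}4<\Big(1-\frac\eta2\Big)\alpha .
\]
Both are null-homotopic in $N_\varepsilon$ within distance $R:=R_1+R'$ of $u(S^2)$. Hence so is $u$.
\end{proof}

\begin{lem}\label{lem:push}
There is a universal $K_0$ such that the following holds. Let $X$ have property $(*)$, let $k\le2$, and let $\varphi:B^{k+1}\to N_r$ be continuous with $\varphi(S^k)\subset X$. Then there is a continuous map $\varphi':B^{k+1}\to N_{r/2}$ which agrees with $\varphi$ on $S^k$ and satisfies $\|\varphi'-\varphi\|\le K_0r$ everywhere.
\end{lem}

\begin{proof}
Let $\delta\le\frac1{10}$ be given by Proposition~\ref{prop:contract} for $\alpha=28$ and $\varepsilon=\frac1{10}$. Put $f(z):=\dist(\varphi(z),X)$ and let $0<\tau\le r/2$ be small. Triangulate $B^{k+1}$ so that the image of each simplex has diameter at most $\tau$. We identify each simplex with a standard one.

We define a map $\psi$ skeleton by skeleton. For a vertex $x$ choose $\psi(x)\in X$ with $\|\psi(x)-\varphi(x)\|\le f(x)+\tau$. For a simplex $\Delta$ let $s=s(\Delta)$ be the diameter of the $\psi$-image of its vertex set. If $s=0$, let $\psi$ be constant on $\Delta$. Otherwise we use the previous results at scale $s$, as follows.

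An edge is sent to a Lipschitz curve in $X$ of length at most $2s$. The boundary of a triangle is then a loop in $X$ of length at most $6s$. By Lemma~\ref{lem:fill} it bounds a Lipschitz disc in $N_{\delta s}$ with $\A<7s^2$. The boundary of a tetrahedron is then a Lipschitz sphere in $N_{\delta s}$ with $\A<28s^2$, and we fill it using Proposition~\ref{prop:contract}. In each case $\psi(\Delta)\subset N_{s/10}$ and $\diam\psi(\Delta)\le K_1s$, where $K_1$ is universal.

If $z\in\Delta$ and $x$ is a vertex of $\Delta$, then $\|\psi(x)-\varphi(z)\|\le f(z)+3\tau$. Hence $s(\Delta)\le2(f(z)+3\tau)\le5r$. So $\psi$ takes values in $N_{r/2}$, and
\[
\|\psi(z)-\varphi(z)\|\le K_2\,(f(z)+3\tau),\qquad K_2:=2K_1+1 .
\]
Set $\varphi':=\varphi+\min\{1,f/\tau\}\,(\psi-\varphi)$. This map equals $\varphi$ on $S^k$ and equals $\psi$ where $f\ge\tau$. Elsewhere its distance to $X$ is at most $(1+4K_2)\tau$, which is less than $r/2$ for small $\tau$. We may take $K_0:=3K_2$.
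\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:star} the space $X$ has property $(*)$. Let $\varphi:S^k\to X$ be continuous, with image of diameter $D>0$. The linear cone from a point of its image is an extension $\varphi_0:B^{k+1}\to N_{2D}$ of diameter $D$. Repeated use of Lemma~\ref{lem:push} gives extensions $\varphi_j$ with values in $N_{2^{1-j}D}$ and with $\|\varphi_{j+1}-\varphi_j\|\le2^{1-j}K_0D$. They converge uniformly. As $X$ is closed in $E$, the limit is an extension of $\varphi$ with values in $X$. Its image has diameter at most $(1+8K_0)D$.
\end{proof}

\section{Proof of Theorem~\ref{thm:AR}}

We combine the stability of Dehn functions with the circumcenter construction. Centers of finite sets are a familiar tool for contracting Rips complexes, see \cite{Zar, Centers}. For a non-empty bounded set $S\subset X$ put $r_S(x):=\sup_{y\in S}d(x,y)$ and $\rad S:=\inf_Xr_S$.

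\begin{lem}\label{lem:centers}
There is $\varepsilon_0>0$ such that the following holds in every complete length space $X$ with $C(X)\le\frac1{4\pi}+\varepsilon_0$. Let $S\subset T$ be non-empty finite subsets of $X$ and let $D:=\diam T$. If $r_S(x)\le\rad S+\varepsilon_0D$ and $r_T(y)\le\rad T+\varepsilon_0D$, then $d(x,y)\le\frac34D$.
\end{lem}

\begin{proof}
The case $D=0$ is trivial. If the lemma fails, then after rescaling there are counterexamples $X_n,S_n,T_n,x_n,y_n$ for $\varepsilon_0=1/n$ with $D=1$. Choose base points in $S_n$ and pass to ultralimits $X_\omega,S,T,x,y$. By Proposition~\ref{prop:ultra} we have $C(X_\omega)\le\frac1{4\pi}$, so $X_\omega$ is $\CAT(0)$.

For every point $z=(z_n)$ of $X_\omega$ we have $r_S(z)=\lim_\omega r_{S_n}(z_n)$. Hence $x$ minimizes $r_S$, and likewise $y$ minimizes $r_T$. The uniform convexity of squared distances in a $\CAT(0)$ space gives, for all $z$,
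\[
r_S(z)^2\ge r_S(x)^2+d(x,z)^2,\qquad r_T(z)^2\ge r_T(y)^2+d(y,z)^2 .
\]
Taking the supremum over $z\in T$ in the second inequality gives $2r_T(y)^2\le1$. The first one, with $z=y$, then gives $d(x,y)^2\le r_T(y)^2\le\frac12$. This contradicts $d(x,y)\ge\frac34$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AR}]
For each non-empty finite set $S\subset X$ choose a point $c(S)$ with $r_S(c(S))\le\rad S+\varepsilon_0\diam S$. Then $c(\{x\})=x$, and Lemma~\ref{lem:centers} gives
\begin{equation}\label{eq:nested}
d(c(S),c(T))\le\tfrac34\diam T\qquad\text{whenever }S\subset T .
\end{equation}

Let $P$ be a simplicial complex, let $P_j$ be its $j$-th barycentric subdivision, and let $f_0$ map the vertices of $P$ to $X$. Define $f_{j+1}$ on the vertices of $P_{j+1}$ by sending the barycenter of a simplex of $P_j$ with vertex set $V$ to $c(f_j(V))$. Extend each $f_j$ to a map $P\to E$ which is affine on the simplices of $P_j$.

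Let $\Delta$ be a simplex of $P$ and $D:=\diam f_0(\Delta)$. By \eqref{eq:nested}, the $f_j$-image of each simplex of $P_j$ in $\Delta$ has diameter at most $(\frac34)^jD$. Moreover $\|f_{j+1}-f_j\|\le2(\frac34)^jD$ on $\Delta$. So the $f_j$ converge to a map $f:P\to X$ which is continuous on each simplex, and $f(\Delta)$ lies within $9D$ of the image of any vertex of $\Delta$. This bound does not depend on the dimension of $\Delta$.

We conclude by Dugundji's argument \cite{Dug}. Let $Z$ be a metric space, $A\subset Z$ closed and non-empty, and $\varphi:A\to X$ continuous. Choose a locally finite open cover $(U_i)$ of $Z\setminus A$ and points $a_i\in A$ such that $d(z,a_i)\le3\dist(z,A)$ for all $z\in U_i$. Let $P$ be the nerve, let $p:Z\setminus A\to P$ be given by a partition of unity, and set $f_0(i):=\varphi(a_i)$. Then $f\circ p$ is continuous on $Z\setminus A$. If $z$ tends to $a\in A$, then so do all $a_i$ with $z\in U_i$, and hence $f(p(z))\to\varphi(a)$. Thus $f\circ p$ extends $\varphi$ continuously to $Z$, and $X$ is an absolute retract.
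\end{proof}

\section{Proof of Theorem~\ref{thm:spheres}}

Let $g_0$ be the round metric on $S^n$. We use the metrics $g_\varepsilon:=(1+\varepsilon u)g_0$ for a suitable smooth odd function $u$. To first order this does not change the length of any great circle. Since $n\ge3$, each great circle bounds a continuous family of hemispheres, and $u$ can be chosen so that some of them become smaller. To handle all nearby loops as well, we average over cones.

Let $\gamma:\R/2\pi\Z\to S^n$ be a loop of constant speed and length $L>0$ with respect to $g_0$. Let $a\in\R^{n+1}$ be its mean value. If $-p$ is not on $\gamma$, then the geodesic cone from $p$ over $\gamma$ is a Lipschitz disc of $g_0$-area
\[
F(p,\gamma)=\int_0^{2\pi}\Phi_p(\gamma,\gamma')\,dt,\qquad\Phi_p(x,v):=\frac{|p\wedge x\wedge v|}{1+\langle p,x\rangle}.
\]
Its $g_\varepsilon$-area is $F+\varepsilon F_u$, where $F_u(p,\gamma)$ is the integral of $u$ over the cone. Let $dp$ be the uniform probability measure on $S^n$. There is a constant $c_2>0$ such that, for all $e\in\R^{n+1}$,
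\begin{equation}\label{eq:cones}
\int F(p,\gamma)\,dp=L,\qquad\int\langle p,e\rangle F(p,\gamma)\,dp=-c_2L\langle a,e\rangle .
\end{equation}
Indeed, by symmetry $\int\Phi_p(x,v)\,dp$ is a constant multiple of $|v|$ for tangent vectors $v$ at $x$. The constant is $1$, because almost every cone over a great circle is a hemisphere. Next, $\Phi_p$ is invariant under $p\mapsto2\langle p,x\rangle x-p$, and $\Phi_p<\Phi_{-p}$ for almost all $p$ with $\langle p,x\rangle>0$. Hence $\int p\,\Phi_p(x,v)\,dp=-c_2|v|x$.

Write points of $S^n$ as $p=(y,z)\in\R^2\times\R^{n-1}$, and let $c(t):=(\cos t,\sin t,0)$. For $z\ne0$ set $\theta(p):=(0,z/|z|)\in S^{n-2}$. The cone from $p$ over $c$ is the hemisphere with pole $\theta(p)$. Let $\Psi$ be the space of functions
\[
\psi(p)=\phi(\theta(p))\,\mathbf 1_{\{|z|\ge1/2\}},
\]
where $\phi$ is smooth and odd on $S^{n-2}$ and orthogonal to the linear functions. Since $n\ge3$, this space has infinite dimension. Its elements satisfy
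\begin{equation}\label{eq:moments}
\int\psi\,dp=0,\qquad\int\psi\,\theta\,dp=0 .
\end{equation}

\begin{lem}\label{lem:generic}
There is a smooth odd function $u$ on $S^n$ such that for every $Q\in O(n+1)$ some $\psi\in\Psi$ satisfies $\int\psi(p)F_{u\circ Q}(p,c)\,dp<0$.
\end{lem}

\begin{proof}
Fix linearly independent $\psi_1,\dots,\psi_k\in\Psi$, coming from functions $\phi_1,\dots,\phi_k$, with $k>\dim O(n+1)$. For smooth odd $u$ let $\Lambda_Q(u)\in\R^k$ have the components $\int\psi_i(p)F_{u\circ Q}(p,c)\,dp$.

Each linear map $\Lambda_Q$ is onto. Indeed, let $\chi\ge0$ be a non-zero smooth function with compact support in $(0,1)$. The functions given by $u\circ Q=\phi_l(\theta)\chi(|z|)$ produce a positive multiple of the Gram matrix of the $\phi_i$. By compactness there is a finite dimensional space $V$ of smooth odd functions on which every $\Lambda_Q$ is onto. Then $\{(Q,u)\in O(n+1)\times V:\Lambda_Q(u)=0\}$ is a smooth manifold of dimension less than $\dim V$. Its projection to $V$ therefore misses some $u$. For this $u$ and any $Q$, one of the functions $\pm\psi_i$ has the required property.
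\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Let $u$ be as in Lemma~\ref{lem:generic}. We show that $C(S^n,g_\varepsilon)<\frac1{2\pi}$ for all small $\varepsilon>0$. If not, there are a sequence $\varepsilon\searrow0$ and non-constant loops $\gamma=\gamma_\varepsilon$ with
\begin{equation}\label{eq:bad}
\Fill_{g_\varepsilon}(\gamma)\ge\frac{1-\varepsilon^2}{2\pi}\,\ell_{g_\varepsilon}(\gamma)^2 .
\end{equation}
We parametrize them as above, and all limits are taken along this sequence.

We first show that the loops approach great circles. By \eqref{eq:bad} we have $\Fill_{g_0}(\gamma)\ge(1-o(1))L^2/2\pi$. Averaging the cones with the density $1+\langle p,e\rangle$ for a suitable unit vector $e$, we get from \eqref{eq:cones} that $\Fill_{g_0}(\gamma)\le L(1-c_2|a|)$. For $L<2\pi$, Reshetnyak's majorization theorem \cite{Resh} and the isoperimetric inequality in $S^2$ give
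\[
\Fill_{g_0}(\gamma)\le\frac{L^2}{2\pi+\sqrt{4\pi^2-L^2}} .
\]
Together these inequalities force $L\to2\pi$ and $a\to0$.

Let $\hat\gamma_k$ be the Fourier coefficients of $\gamma$, and put $b^2:=\sum_{|k|\ge2}(k^2-1)|\hat\gamma_k|^2$. Since $|\gamma|=1$ and $|\gamma'|=L/2\pi$,
\begin{equation}\label{eq:fourier}
(L/2\pi)^2-1=b^2-|a|^2 .
\end{equation}
So $\nu:=(|a|^2+b^2)^{1/2}$ tends to $0$. The first harmonic $\xi\cos t+\zeta\sin t$ of $\gamma$ is $O(\nu)$-close to $\gamma$ in $W^{1,2}$, and hence uniformly. As $|\gamma|=1$, the vectors $\xi$ and $\zeta$ are orthonormal up to $O(\nu)$. There are thus $Q_\varepsilon\in O(n+1)$ such that $\tilde\gamma:=Q_\varepsilon^{-1}\gamma$ satisfies
\[
\|\tilde\gamma-c\|_{W^{1,2}}=O(\nu).
\]
After passing to a subsequence, $Q_\varepsilon\to Q$. Choose $\psi\in\Psi$ with $|\psi|\le1$ and
\[
\int\psi(p)F_{u\circ Q}(p,c)\,dp=:-c_3<0 ,
\]
and set $\psi_\varepsilon:=\psi\circ Q_\varepsilon^{-1}$.

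Next we expand the area of the cones with $|z|\ge\frac12$. For such $p$ the function $\Phi_p$ is smooth near the points $(c(t),c'(t))$, and it is Lipschitz for $x$ near $c$ and $v$ bounded. Both bounds are uniform in $p$. Hence $F(p,\tilde\gamma)$ equals $2\pi$ plus the first variation in the direction $\tilde\gamma-c$, up to an error $O(\nu^2)$. After an integration by parts, the first variation is the integral of $\tilde\gamma-c$ against a bounded vector field. The radial component $\langle\tilde\gamma-c,c\rangle=-\frac12|\tilde\gamma-c|^2$ contributes $O(\nu^2)$. For the component tangent to $S^n$ only the boundary term appears, because the hemisphere is totally geodesic. Its outer conormal is $-\theta(p)$. Therefore
\[
F(p,\tilde\gamma)=2\pi-2\pi\langle Q_\varepsilon^{-1}a,\theta(p)\rangle+O(\nu^2).
\]
By \eqref{eq:moments} we can fix $\lambda\in(0,\frac12]$, independent of $\varepsilon$, such that
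\begin{equation}\label{eq:second}
\lambda\int\psi_\varepsilon(p)F(p,\gamma)\,dp\le3\nu^2 .
\end{equation}

Let $e:=a/\sqrt{|a|}$, with $e:=0$ if $a=0$. Then $e\to0$, so
\[
W(p):=1+\langle p,e\rangle+\lambda\psi_\varepsilon(p)
\]
is a probability density for small $\varepsilon$. We claim that $\int WF_u\,dp\to-\lambda c_3$. The first summand of $W$ contributes $\int U(\gamma,\gamma')\,dt$, where $U$ is a continuous function on the tangent bundle. Since $u$ is odd, $U(-x,-v)=-U(x,v)$. As $\gamma\to Qc$ in $W^{1,2}$, this contribution tends to zero. The second one is at most $|e|L\max|u|$ in modulus. The third one tends to $-\lambda c_3$, which proves the claim.

Averaging the cones with the density $W$ and using \eqref{eq:cones} and \eqref{eq:second}, we obtain
\[
\Fill_{g_\varepsilon}(\gamma)\le L-c_2L|a|^{3/2}+3(|a|^2+b^2)-\lambda c_3\varepsilon+o(\varepsilon).
\]
On the other hand, $u$ has integral zero over $Qc$, so $\ell_{g_\varepsilon}(\gamma)=L+o(\varepsilon)$. Thus \eqref{eq:bad} and \eqref{eq:fourier} give
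\[
\Fill_{g_\varepsilon}(\gamma)+o(\varepsilon)\ge\frac{L^2}{2\pi}=L+\frac{L}{1+L/2\pi}\,(b^2-|a|^2)\ge L+3b^2-4|a|^2 ,
\]
where we used that $L/(1+L/2\pi)\to\pi$. Combining the two estimates yields
\[
\lambda c_3\varepsilon+c_2L|a|^{3/2}\le7|a|^2+o(\varepsilon).
\]
This is impossible for small $\varepsilon$, because $a\to0$.
\end{proof}

\section{Proof of Corollary~\ref{cor:groups}}

We need the following theorem of Riley \cite{Riley}. If all asymptotic cones of a finitely generated group are $N$-connected, then the group is of type $F_{N+1}$ and its $N$-th order Dehn function is polynomially bounded.

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Every asymptotic cone of $G$ is bilipschitz homeomorphic to an ultralimit $X_\omega$ of spaces $X_n=(X,d/r_n)$ with $r_n\to\infty$. We have $\delta_{X_n}(r)=r_n^{-2}\delta_X(r_nr)$, so Proposition~\ref{prop:ultra} gives $C(X_\omega)\le C$. The space $X_\omega$ is complete and geodesic. In case (1) it is $2$-connected by Theorem~\ref{thm:main}, and in case (2) it is contractible by Theorem~\ref{thm:AR}. Riley's theorem gives the remaining assertions.
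\end{proof}

\end{document}
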